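\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[1]

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal A}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
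\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Weyl CM fields and Jacobians of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

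\begin{abstract}
A CM field of degree $2g$ is a Weyl field if its normal closure has
Galois group $\{\pm1\}^g\rtimes S_g$. This is the generic case. We prove
that, for $g$ larger than an effectively computable constant, no curve
of genus $g$ has a Jacobian with complex multiplication by the ring of
integers of a Weyl field. Hence there are only finitely many such curves
in all genera $g\ge4$ taken together.

The proof produces a Galois conjugate of the abelian variety whose
nonzero periods all have squared length greater than $g^{1/10}$.
By a theorem of Buser and Sarnak, this conjugate is not a Jacobian.
The main step is an unconditional sieve bound that is uniform in both
the degree and the discriminant of the field.
\end{abstract}

\maketitle

\section{Introduction}

Coleman conjectured that only finitely many curves of a given genus
$g\ge4$ have a Jacobian with complex multiplication (CM). This fails for
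$4\le g\le7$. See the survey of Moonen and Oort \cite{MoonenOort}, who
also ask how CM Jacobians can be constructed. Tafazolian recently answered
their Question~6.2 in unbounded genus. He showed that certain quotients of
Fermat curves with simple CM Jacobians have no nontrivial automorphisms
\cite{Tafazolian}. As in all the families of unbounded genus known to us,
the CM fields are abelian over $\Q$. In this paper we show that the ring
of integers of a generic CM field never occurs in large genus.

Let $K$ be a CM field of degree $2g$. The Galois group of its normal
closure embeds in $W_g=\{\pm1\}^g\rtimes S_g$. Following Chai and Oort,
we call $K$ a \emph{Weyl CM field} if the Galois group is all of $W_g$.
They deduced from the Andr\'e--Oort conjecture that, for each $g\ge4$,
only finitely many Jacobians of dimension $g$ have CM by a Weyl field
\cite{ChaiOort}. Tsimerman proved that conjecture for $\mathcal A_g$
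\cite{TsimermanAO}. A recent preprint of Chen gives finiteness of all CM
Jacobians in each genus $g\ge1000$ \cite{Chen}. These results treat one
genus at a time, and they do not say which curves lie in the finite sets.

We say that an abelian variety of dimension $g$ has \emph{CM by $\OO_K$}
if the ring of integers $\OO_K$ embeds in its endomorphism ring.
Curves are smooth and projective, and all varieties are over $\C$.

\begin{introthm}[Weyl CM fields]\label{thm:A}
There is an effectively computable constant $g_0$ with the following
property. Let $K$ be a Weyl CM field of degree $2g$ with $g\ge g_0$.
Then no curve of genus $g$ has a Jacobian with CM by $\OO_K$.
More generally, no Jacobian of dimension $g$ has an isogeny of degree at
most $g^{g/10^5}$ onto an abelian variety with CM by $\OO_K$.
\end{introthm}

There is no condition on the discriminant of $K$ or on the splitting of
primes. The proof uses neither the Andr\'e--Oort theorem nor the Riemann
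hypothesis. Together with the theorem of Chai and Oort it gives the
following statement.

\begin{introcor}\label{cor:B}
Among all curves of genus at least four, only finitely many isomorphism
classes have a Jacobian with CM by the ring of integers of a Weyl CM field.
\end{introcor}

Let $F$ be the maximal real subfield of $K$. If $K/F$ is ramified at a
finite prime, then principally polarized abelian varieties with CM by
$\OO_K$ exist. When $K$ is a Weyl field they are simple, so for $g=2,3$
they are Jacobians. The bound four in the corollary is therefore sharp.

For a principally polarized abelian variety $A=\C^g/\Lambda$ with
Hermitian form $H$, let $\mu(A)$ be the minimum of $H(v,v)$ over the
nonzero $v\in\Lambda$. Buser and Sarnak proved that
\begin{equation}\label{eq:BS}
 \mu(J)\le\frac3\pi\log(4g+3)
\end{equation}
for the Jacobian $J$ of any curve of genus $g\ge2$ \cite{BuserSarnak}.
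See also \cite[(BS2)]{Lazarsfeld}. By an averaging argument they also found
abelian varieties with $\mu(A)\gg g$. We average instead over a finite
class group. Let $G$ be the group of fractional ideals $\fc$ of $K$ with
$\fc\bar\fc=\OO_K$, modulo the ideals $(x)$ with $x\bar x=1$.
If $A=\C^g/\fa$ has CM by $\OO_K$, put $A_\fc=\C^g/\fc\fa$, with the same
Riemann form. Let $D$ be the absolute value of the discriminant of $K$,
let $\rho_0$ be the largest real zero of $\zeta_K/\zeta_F$, and put
\[
 \delta_K=\min\{1,\,(1-\rho_0)\log D\}.
\]

\begin{introthm}[Short periods]\label{thm:C}
Let $K$ be a CM field of degree $2g$ with $g\ge g_0$ and with no proper
CM subfield. Let $A$ be a principally polarized abelian variety with CM
by $\OO_K$. The proportion of classes $\fc\in G$ with
$\mu(A_\fc)\le g^{1/10}$ is at most $\delta_K^{-1}g^{-g/10^5}$.
\end{introthm}

For a Weyl field, at least a quarter of the $A_\fc$ are Galois conjugates
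of $A$. Moreover $\delta_K^{-1}$ is at most exponential in $g$, by work of
Hoffstein and Jochnowitz \cite{HJ}. The conjugates of a Jacobian are
Jacobians, so the first assertion of Theorem~\ref{thm:A} follows from
\eqref{eq:BS} and Theorem~\ref{thm:C}.

To prove Theorem~\ref{thm:C}, we bound the number of classes with a short
period by a divisor sum over the points of a lattice of rank $g$ in a small
region. We compare this sum with the class number formula. Such unfoldings
go back to Hecke; see \cite{ELMV}. Khayutin used sieve bounds and the absence
of exceptional zeros to study CM points on products of Shimura curves
\cite{Khayutin}. Our treatment of the sum follows the plan of Erd\H os and
Shiu \cite{Erdos,Shiu}.

The difficulty is uniformity. The size of the region gains only a factor
$g^{cg}$, while $D$ is arbitrary. We therefore cannot lose any power of
$\log D$, nor a constant such as $2^{g^2}$. Since the lattice may be very
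skew, its points need not be equidistributed modulo ideals of norm $D^{1/g}$.
The obstruction comes from elements of $K$ of small height. In
Section~\ref{sec:height} we multiply such elements together to show that
they are rare. Products of small elements have been used to study successive
minima of rings of integers \cite{BSTTTZ,Vemulapalli}. In
Section~\ref{sec:large} we reveal the prime factors of a lattice point one
at a time and show that few of the steps are obstructed. In
Section~\ref{sec:sieve} we treat the genus characters of $K/F$, using a form
of the $q$-analogue of van der Corput's method \cite{GrahamRingrose}.
Section~\ref{sec:sum} combines these estimates.

\begin{remark}
Some hypothesis on the Galois group is necessary, since the Jacobian of
$y^2=x^p-1$ has CM by $\Z[\zeta_p]$ for every odd prime $p$. We expect
Theorem~\ref{thm:A} to hold for isogenies of any degree, that is, for all
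orders of $K$. We do not prove this. We have not computed $g_0$, and the
value given by the proof is very large.
\end{remark}

\section{Short periods and Galois conjugates}\label{sec:periods}

\subsection{Notation}
Throughout, $g$ is sufficiently large and $K$ is a CM field of degree $2g$
with no proper CM subfield. Equivalently, every nonzero element of
$K^-=\{\alpha:\bar\alpha=-\alpha\}$ generates $K$. Weyl fields have this
property, since the sign changes in $W_g$ show that the $2g$ conjugates of
such an element are distinct.

Let $\chi$ be the quadratic character of $K/F$. Let $\Delta$ be the norm of
the relative discriminant, and let $t$ be the number of ramified finite
primes of $K/F$. Thus $D=D_F^2\Delta$. Put
\[
 \ell=\log D,\qquad R=g^{1/10},\qquad \theta=10^{-4},\qquad \kappa=g^\theta.
\]
Minkowski's bound gives $\ell\ge g$. The letter $C$ denotes an absolute
constant which may change from line to line. A constant $C_a$ may depend on
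the parameter $a$. The absolute constants $C_1,C_2,C_3$ keep their values.
All constants are effective.

Unless stated otherwise, ideals are nonzero ideals of $\OO_F$, and $N$ is the
absolute norm. For a prime $\fp$ let $p(\fp)$ be the rational prime below it,
and write $N\fp=p(\fp)^{\deg\fp}$. An ideal is \emph{$y$-smooth} if
$p(\fp)\le y$ for all its prime factors. We write $\fb_y$ for the largest
$y$-smooth divisor of $\fb$, and $\Omega_y(\fb)$ for the number of prime
factors of $\fb/\fb_y$, counted with multiplicity. Let $\tau$ be the divisor
function. Let $r(\fb)=\sum_{\fq\mid\fb}\chi(\fq)\le\tau(\fb)$ be the number of
ideals of $\OO_K$ with relative norm $\fb$.

The degrees of the primes above $p$ add up to at most $g$. Mertens' estimates
therefore give
\begin{equation}\label{eq:mertens}
 \sum_{p(\fp)\le x}\frac{\log N\fp}{N\fp}\le C_1g\log x,\qquad
 \prod_{y<p(\fp)\le x}\Bigl(1-\frac1{N\fp}\Bigr)^{-1}
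 \le\Bigl(\frac{C\log 2x}{\log 2y}\Bigr)^g
\end{equation}
for $1\le y\le x$. For $a,\varepsilon>0$, the usual proof of the divisor
bound gives
\begin{equation}\label{eq:divisor}
 \tau(\fb)^a\le C_{a,\varepsilon}^{\,g}\,N\fb^{\varepsilon}.
\end{equation}
Put
\[
 \Pi(y)=\prod_{p(\fp)\le y}\Bigl(1-\frac{\chi(\fp)}{N\fp}\Bigr)^{-1},\qquad
 \Pi=\Pi(D^{1/g}),\qquad \Theta(y)=1+\log\frac{\ell}{g\log y}.
\]
By \eqref{eq:mertens}, for $2\le y\le D^{1/g}$ we have
\begin{equation}\label{eq:Pi}
 \Pi(y)\le e^{Cg\Theta(y)}\,\Pi,\qquad \Pi\ge(C\ell/g)^{-g}\ge\ell^{-g}.
\end{equation}
We often use the \emph{packing bound}: in a real normed space of dimension
$n$, a ball of radius $X$ contains at most $(1+2X/d)^n$ points with mutual
distances at least $d$.

\subsection{The lattice of norms}
Let $A$ be a principally polarized abelian variety of dimension $g$ with
$K\subseteq\End(A)\otimes\Q$. Then $A=\C^g/\Phi(\Lambda)$ for a CM type
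$\Phi=(\varphi_1,\dots,\varphi_g)$ and a lattice $\Lambda\subset K$. The
Riemann form is $\Tr_{K/\Q}(\xi v\bar v')$ for some $\xi\in K^-$, and
\[
 H(v,v)=2\sum_j|\varphi_j(\xi v\bar v)|.
\]
Put $\fa=\OO_K\Lambda$ and $m=[\fa:\Lambda]$. We assume throughout that
$m\le g^{g/2}$. Call a class in $G$ \emph{short} if, for a representative
$\fc$, there is a nonzero $v\in\fc\fa$ with $H(v,v)\le R$.

For $\alpha\in K$ put $\|\alpha\|=\max_j|\varphi_j(\alpha)|$. Embed $K^-$ in
$\R^g$ by the coordinates $\alpha_j=\im\varphi_j(\alpha)$. The standard inner
product is then $\langle\alpha,\beta\rangle=-\Tr_{F/\Q}(\alpha\beta)$. Let
\[
 \fL=\xi\,N_{K/F}(\fa)\subset K^-,
\]
and let $M$ be its dual lattice. Both are $\OO_F$-modules of rank one, and
$\fq\fL$ is dual to $\fq^{-1}M$. Writing $\fD$ for differents, we have
$M=\xi^{-1}N_{K/F}(\fa)^{-1}\fD_F^{-1}$. The dual of $\fa$ for the Riemann form
is $\fa^\vee=(\xi\bar\fa\fD_K)^{-1}$. It has index $m^2$ in $\fa$, because
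$\Lambda$ is self-dual. Hence $M\OO_K=\fa^\vee\fa^{-1}\fD_{K/F}$ is an integral
ideal of $K$ of norm $m^2\Delta$. It follows that
\begin{equation}\label{eq:M}
 M\subset\OO_K,\qquad \covol(M)=m\sqrt{D/D_F},\qquad
 \prod_j|\alpha_j|\ge\frac{\sqrt\Delta}{N\fq}\quad(0\ne\alpha\in\fq^{-1}M).
\end{equation}
A nonzero $\beta\in\fL$ defines an ideal $(\beta)=\beta\fL^{-1}$ of $\OO_F$ with
\begin{equation}\label{eq:norm}
 N(\beta)=m\sqrt D\,\prod_j|\beta_j|.
\end{equation}
The symbols $r(\beta)$, $\beta_y$ and $\Omega_y(\beta)$ refer to this ideal.
We write $\fq\mid\beta$ for $\beta\in\fq\fL$. Put
\[
 \BB=\Bigl\{\beta\in\fL:\ \sum_j|\beta_j|\le R,\ \
 \beta/\xi\in N_{K/F}(K^\times)\Bigr\}.
\]
By \eqref{eq:norm}, $N(\beta)\le D$ for $\beta\in\BB$.

\begin{lemma}\label{lem:unfold}
The proportion of short classes in $G$ is at most
\[
 \frac{(2\pi)^g}{\sqrt{D/D_F}\,L(1,\chi)}\cdot2^t\sum_{\beta\in\BB}r(\beta).
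\]
\end{lemma}

\begin{proof}
Let $v\in\fc\fa$ be nonzero with $H(v,v)\le R$. Then $\beta=\xi v\bar v$ lies
in $\BB$, and $v(\fc\fa)^{-1}$ is an ideal of $\OO_K$ with relative norm
$(\beta)$. If $(\fc',v')$ gives the same $\beta$ and the same ideal, then
$\fc'=x\fc$ with $x=v'/v$ and $x\bar x=1$. So there are at most
$\sum_{\BB}r(\beta)$ short classes.

The map $\fb\mapsto\fb/\bar\fb$ induces a surjection $\Cl(K)\to G$. By
Hilbert's Theorem~90, each class in its kernel contains an ideal fixed by
conjugation. Such an ideal is an ideal of $F$ times a product of distinct
ramified primes. Thus the kernel has order at most $2^th_F$. The class number
formula gives
\[
 2^t|G|\ge h_K/h_F\ge(2\pi)^{-g}\sqrt{D/D_F}\,L(1,\chi).\qedhere
\]
\end{proof}

\subsection{Galois conjugates}
It is known that the reciprocity map has a small cokernel in the Weyl case;
see \cite{TsimermanBS}. We need the following uniform version.

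\begin{lemma}\label{lem:galois}
Suppose that $K$ is a Weyl field and that $\mu(A^\sigma)\le R$ for every
$\sigma\in\Aut(\C)$. Then at least a quarter of the classes in $G$ are short.
\end{lemma}

\begin{proof}
Let $\widetilde K\subset\C$ be the normal closure. For a fractional ideal
$\mathfrak X$ of $\widetilde K$ put
\[
 N_\Phi(\mathfrak X)=\prod_j\varphi_j^{-1}
 \bigl(N_{\widetilde K/\varphi_jK}\,\mathfrak X\bigr).
\]
By the main theorem of complex multiplication \cite[Theorem~5.15]{Shimura},
some conjugate $A^\sigma$ has type $\Phi$, a lattice contained in
$N_\Phi(\mathfrak X)^{-1}\fa$, and the Riemann form given by
$N(\mathfrak X)\xi$. So the class of $N_\Phi(\mathfrak X)^{-1}$ is short
whenever $N(\mathfrak X)=1$. These classes form a subgroup $G_0$ of $G$.

Let $p$ split completely in $\widetilde K$ and let $\fP$ be a prime of $K$ above
$p$. Choose a prime $\fQ$ of $\widetilde K$ above $\varphi_1\fP$. Let
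$\epsilon\in W_g$ send $\varphi_1$ to $\bar\varphi_1$ and fix the other
$\varphi_j$. Then $N_\Phi(\fQ/\epsilon\fQ)=\fP/\bar\fP$. Hence $G_0$ contains
the image of the subgroup of $\Cl(K)$ generated by all such $\fP$. Every prime
that splits completely in $\widetilde K$ splits completely in the class field of
this subgroup. By Chebotarev's theorem, the class field lies in $\widetilde K$.
Its Galois group over $K$ is an abelian quotient of
$\Gal(\widetilde K/K)\cong W_{g-1}$, so it has order at most four.
Thus $[G:G_0]\le4$.
\end{proof}

\section{The value \texorpdfstring{$L(1,\chi)$}{L(1,chi)}}\label{sec:L}

We use two facts from Stark's paper \cite[\S2]{Stark}. Let $E\ne\Q$ be a number
field and let $D_E$ be the absolute value of its discriminant. First, $\zeta_E$
has at most one zero, counted with multiplicity, in the region
$1-\re s,\ |\im s|\le1/(4\log D_E)$. Such a zero is real. Second, for
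$1<s\le2$ the sum over the nontrivial zeros satisfies
\begin{equation}\label{eq:stark}
 -\frac{\zeta_E'}{\zeta_E}(s)+\sum_\rho\re\frac1{s-\rho}
 \le\frac1{s-1}+\frac1s+\frac12\log D_E.
\end{equation}

\begin{lemma}\label{lem:L}
We have $L(1,\chi)\ge C^{-g}\,\delta_K\,\Pi$.
\end{lemma}

\begin{proof}
Put $s_0=1+1/\ell$. At $s=s_0$ the right side of \eqref{eq:stark} is $O(\ell)$
for $E=F$ and for $E=K$. Taking $E=F$, we get
\[
 \sum_{p(\fp)>D^{1/g}}N\fp^{-s_0}
 \le-\frac g\ell\,\frac{\zeta_F'}{\zeta_F}(s_0)\le Cg.
\]
By \eqref{eq:mertens}, the sum of $N\fp^{-1}-N\fp^{-s_0}$ over the remaining
primes is bounded. Hence $L(s_0,\chi)\ge C^{-g}\Pi$.

The Hadamard product of $L(s,\chi)$ gives
\[
 \log\frac{L(s_0,\chi)}{L(1,\chi)}
 \le C+\sum_\rho\log\Bigl|\frac{s_0-\rho}{1-\rho}\Bigr|,
\]
where $\rho$ runs over its nontrivial zeros. These are zeros of $\zeta_K$.
If $|1-\rho|\ge1/(4\ell)$, then $|s_0-\rho|\le5|1-\rho|$, and
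\[
 \log\Bigl|\frac{s_0-\rho}{1-\rho}\Bigr|
 \le\frac{(s_0-1)(s_0-\re\rho)}{|1-\rho|^2}
 \le\frac{25}\ell\,\re\frac1{s_0-\rho}.
\]
By \eqref{eq:stark}, these terms have a bounded sum. The only possible
remaining zero is $\rho_0$, and it contributes at most $\log(2/\delta_K)$.
\end{proof}

Stark's general lower bound for $\delta_K$ involves $g!$, which is too weak
here. Hoffstein and Jochnowitz obtained a wider zero-free region when $F$ has
Galois group $S_g$ \cite{HJ}. See also \cite{Dixit}. We include a proof of the
statement we need.

\begin{lemma}[Hoffstein--Jochnowitz]\label{lem:HJ}
If $K$ is a Weyl field, then $\delta_K\ge1/(4^{g+1}g)$.
\end{lemma}

\begin{proof}
Suppose not. The field $\widetilde K$ is a compositum of $g$ conjugates of $K$,
so the root discriminant of each of its subfields is at most $D^{1/2}$. Hence
the zeta function of a subfield of degree at most $4^gg$ has at most a simple
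zero at $\rho_0$.

For a subgroup $S\subseteq S_g$ put $\widetilde S=\{\pm1\}^g\rtimes S$. Suppose
that $[S_g:S]\le4^{g-1}g$. Two distinct characters of $\widetilde S$ with values
in $\{\pm1\}$ give Hecke $L$-functions that are factors of the zeta function of
one subfield of degree at most $4^gg$. Thus
\begin{equation}\label{eq:one}
 \text{at most one character $\widetilde S\to\{\pm1\}$ has an $L$-function
 vanishing at $\rho_0$.}
\end{equation}
If $S$ fixes the letter $i$, the $i$th sign is a character $\chi_i$ of
$\widetilde S$. For $S$ fixing $1$ and $\psi:S\to\{\pm1\}$, let
$n(S,\psi)\ge0$ be the order of $L(s,\chi_1\psi)$ at $\rho_0$. By assumption
$n(S_{g-1},1)>0$.

Suppose that $n(S'\times S_k,\psi'\otimes\psi'')>0$, where $k\ge2$, the group
$S'$ acts on the other letters, and the index is as in \eqref{eq:one}. The
identity $\sum_{j=0}^k(-1)^j\Ind_{S_j\times S_{k-j}}^{S_k}(1\otimes\sgn)=0$
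\cite[Chapter~I, \S\S2 and~7]{Macdonald} gives
\[
 \sum_{j=0}^k(-1)^j\,
 n(S'\times S_j\times S_{k-j},\,\psi'\otimes1\otimes\sgn)=0.
\]
By \eqref{eq:one}, exactly one of the terms $j=0,k$ is nonzero. So a term with
$0<j<k$ is nonzero. Repeat the argument with the smaller of $S_j$ and
$S_{k-j}$. Each step multiplies the index by at most $2^k$ and at least halves
$k$. Starting from $S_{g-1}$, the index therefore stays below $4^{g-1}g$.

We reach a group $S$ that fixes $1$ and another letter $i$, with
$n(S,\psi)>0$. Conjugation by the transposition $(1\,i)$ shows that
$L(s,\chi_1\psi)=L(s,\chi_i\psi)$. This contradicts \eqref{eq:one}.
\end{proof}

\section{Elements of small height}\label{sec:height}

In Sections~\ref{sec:height}--\ref{sec:sieve} we assume
\begin{equation}\label{eq:largeD}
 \ell\ge3g\log g.
\end{equation}
For $\Q$-subspaces $U,U'$ of $K$, let $UU'$ be the span of all products. The
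linear Kneser theorem of Hou, Leung and Xiang \cite{HLX} states that, for
nonzero $U$ and $U'$,
\[
 \dim UU'\ge\dim U+\dim U'-\dim\{x\in K:xUU'\subseteq UU'\}.
\]

\begin{lemma}\label{lem:rank}
Let $\sigma\ge1$. Let $U\subseteq K$ be spanned by elements $x\in\fq^{-1}\OO_K$
with $\|x\|\le\sigma$. If $U$ contains $1$ and a nonzero element of $K^-$, then
\[
 \dim U\le120\,g\,\frac{\log(\sigma^gN\fq)}{\ell}.
\]
\end{lemma}

\begin{proof}
Put $n=\dim U$ and $k=\lceil4g/n\rceil\le6g/n$. We claim that $U^k=K$.
Otherwise the stabilizer of $U^k$ is a proper subfield $E$. Since $U$ contains
$1$ and generates $K$, we have $\dim EU\ge2\dim E$. For $j\le k$ the stabilizer
of $(EU)^j$ is contained in $E$. By Kneser's theorem, each multiplication by
$EU$ raises the dimension by at least $\dim EU-\dim E\ge n/2$. Hence
$\dim U^k\ge(k+1)n/2>2g$, which is impossible.

So $K$ has a basis of elements $x\in\fq^{-k}\OO_K$ with $\|x\|\le\sigma^k$.
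Hadamard's inequality for the matrix of their conjugates gives
$\sqrt D\,N\fq^{-2k}\le(2g)^g\sigma^{2gk}$. By \eqref{eq:largeD},
$(2g)^g\le D^{2/5}$. Thus $\ell/10\le2k\log(\sigma^gN\fq)$.
\end{proof}

For $\alpha\in K^-$ put $\den\alpha=\{x\in\OO_F:x\alpha\in M\}$, and let
\[
 \HH(X)=\{\alpha\in K^-:\ \|\alpha\|\le\kappa,\ N(\den\alpha)\le X\}.
\]

\begin{proposition}\label{prop:count}
Let $0<\delta<1$ and let $g$ be large in terms of $\delta$. If
$\ell^g\le X\le D^{1/(\log g)^{3/2}}$, then $|\HH(X)|\le X^\delta$.
\end{proposition}

\begin{proof}
Suppose that $|\HH(X)|>X^\delta$. Choose $k$ with
$\delta g/40<2^k\le\delta g/20$. We find $\alpha_1,\dots,\alpha_k\in\HH(X)$
such that the $2^k$ products over subsets are linearly independent. Since
$\kappa^g\le X$, Lemma~\ref{lem:rank} then gives
\[
 2^k\le240\,gk\,\frac{\log X}{\ell}\le\frac{Cg}{\sqrt{\log g}},
\]
which is a contradiction.

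Suppose that $\alpha_1,\dots,\alpha_i$ have been found, with $0\le i<k$. Let
$x_1,\dots,x_n$ be their subset products, where $n=2^i$. Put
$\Gamma=\sum\Z x_j$ and $\fq=\prod_{j\le i}\den\alpha_j$. If we cannot continue,
then for every nonzero $\alpha\in\HH(X)$ the $2n$ elements $x_j,\alpha x_j$ are
linearly dependent.

These elements satisfy $\|x\|\le X^{k/g}$. They lie in
$(\fq\den\alpha)^{-1}\OO_K$, whose nonzero elements satisfy
$\|x\|\ge X^{-k/g}$. By the packing bound, their $(B+1)^{2n}$ combinations with
coefficients in $\{0,\dots,B\}$ take at most $(5nBX^{2k/g})^{2n-1}$ values.
Two of them agree once $B\ge(5nX^{2k/g})^{2n}$, and this bound is at most
$e^{C\ell}$. We obtain nonzero $u_\alpha,u_\alpha'\in\Gamma$ with
\[
 \alpha u_\alpha=u'_\alpha,\qquad \|u_\alpha\|\le e^{C\ell}.
\]

Call a rational prime \emph{good} for $\alpha$ if it divides none of $N\fq$,
$N(\den\alpha)$ and the norm of the integral ideal $u_\alpha\fq\OO_K$. All but
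$Cg\ell$ primes are good. Put $P=X^{4/g}\ge\ell^4$. The interval $(P,2P]$
contains at least $\ell^3$ primes, so one of them, say $p$, is good for at least
half of the nonzero $\alpha\in\HH(X)$.

For these $\alpha$, the element $u_\alpha$ is a unit at $p$. The class of
$\alpha$ in $\OO_K/p\OO_K$ is thus determined by the classes of $u_\alpha$ and
$u'_\alpha$ in $\Gamma/p\Gamma$. So at most $p^{2n}$ classes occur. If two
distinct elements $\alpha,\alpha'$ had the same class, then $\alpha-\alpha'$
would lie in $p(\den\alpha\den\alpha')^{-1}\OO_K$. This would give
$p\le2\kappa X^{2/g}<P$. Hence
\[
 |\HH(X)|\le1+2(2P)^{2n}\le1+2X^{\delta/4}<X^\delta,
\]
contrary to our assumption.
\end{proof}

\section{Large prime factors}\label{sec:large}

\subsection{The weighted average}
Fix an even function $w_0$ on $\R$ with integral one, with Fourier transform
supported in $[-1,1]$, and with $w_0(x)\asymp(1+x^2)^{-2}$. A multiple of the
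convolution of $(\sin(\pi x/2)/x)^4$ with the indicator of $[-1,1]$ has these
properties. Put
\[
 w(\beta)=\prod_jw_0(\kappa\beta_j),\qquad
 W(\alpha)=\prod_j\widehat w_0(\alpha_j/\kappa),\qquad
 V=\kappa^{-g}m\sqrt{D/D_F}.
\]
Then $w>0$ everywhere and $w\ge C^{-g}$ on $\BB$. Also $|W|\le W(0)=1$, and
$W(\alpha)=0$ for $\|\alpha\|\ge\kappa$.

A function $f$ on $\fL$ is \emph{periodic modulo $\fq$} if it is invariant under
$\fq\fL$. It has an expansion $f=\sum\widehat f(\alpha)e_\alpha$ over
$\alpha\in\fq^{-1}M/M$, where $e_\alpha(\beta)=e^{2\pi i\langle\alpha,\beta\rangle}$.
We put $\widehat f(\alpha)=0$ for $\alpha\notin\fq^{-1}M$. By \eqref{eq:M} and
Poisson summation,
\begin{equation}\label{eq:poisson}
 \EE(f):=\frac1V\sum_{\beta\in\fL}w(\beta)f(\beta)
 =\sum_{\alpha\in K^-}W(\alpha)\widehat f(\alpha).
\end{equation}

\subsection{Exceptional steps}
Fix $y,Q\ge1$ and put $\sigma=\kappa Q$. Assume that $\sigma^g\le D^\theta$.
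Call a function $f\ge0$ on $\fL$ \emph{$\fq$-admissible} if it is a linear
combination of functions periodic modulo ideals $\fq\fe$, where each $\fe$ is
$y$-smooth and $N\fe\le Q$. Let $U(\fq)$ be the $\Q$-span of the
$\alpha\in\fq^{-1}M$ with $\|\alpha\|\le\sigma$, and put
$\Gamma(\fq)=U(\fq)\cap\fq^{-1}M$. For a prime $\fp$, let $\iota(\fq,\fp)$ be
the order of the image of $\Gamma(\fq\fp)$ in $(\fq\fp)^{-1}M/\fq^{-1}M$.
We call the step from $\fq$ to $\fq\fp$ \emph{exceptional} if
$\iota(\fq,\fp)>N\fp^{1/4}$.

\begin{lemma}\label{lem:step}
Let $f$ be $\fq$-admissible, let $p(\fp)>y$, and put $n=v_\fp(\fq)$. Then
\[
 \EE\bigl(f\cdot\one_{\fp^{n+1}\mid\beta}\bigr)
 \le\frac{\iota(\fq,\fp)}{N\fp}\,\EE(f).
\]
\end{lemma}

\begin{proof}
The indicator is the average of $e_z$ over $Z=\fp^{-n-1}M/M$. This group
surjects onto $(\fq\fp)^{-1}M/\fq^{-1}M$. Let $Z'$ be the preimage of the image
of $\Gamma(\fq\fp)$. Then $|Z'|/|Z|=\iota(\fq,\fp)/N\fp$.

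Suppose that $\EE(fe_z)\ne0$. By \eqref{eq:poisson}, there is an
$\alpha\in z+(\fq\fe)^{-1}M$ with $\|\alpha\|<\kappa$, for one of the ideals
$\fe$. The element $N\fe\cdot\alpha$ lies in $N\fe\cdot z+\fq^{-1}M$ and
satisfies $\|N\fe\cdot\alpha\|\le\sigma$. So it belongs to $\Gamma(\fq\fp)$, and
$N\fe\cdot z\in Z'$. Since $N\fe$ is prime to $p(\fp)$, we get $z\in Z'$.
Finally $|\EE(fe_z)|\le\EE(f)$, because $f\ge0$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\fq_i=\fq_{i-1}\fp_i$ for $1\le i\le n$, where $p(\fp_i)\le x$ and
$N\fq_n\le D^{2\theta}$. The sum of $\log N\fp_i$ over the exceptional steps is
at most
\[
 \tfrac12\log N\fq_n+4g\log(g\sigma x).
\]
\end{lemma}

\begin{proof}
Write $U_i=U(\fq_i)$, $\Gamma_i=\Gamma(\fq_i)$ and $d_i=\dim U_i$. The spaces
$U_i$ increase. If $U_n\ne0$, Lemma~\ref{lem:rank} applies to $\Q+U_n$. In all
cases $d_n\le360\,\theta g\le g/8$.

Put $\iota_i'=[\Gamma_i\cap U_{i-1}:\Gamma_{i-1}]$. The group
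$\Gamma_i/(\Gamma_i\cap U_{i-1})$ is free of rank $d_i-d_{i-1}$, and $p(\fp_i)$
kills $\fq_i^{-1}M/\fq_{i-1}^{-1}M$. Hence
\[
 \iota(\fq_{i-1},\fp_i)\le x^{d_i-d_{i-1}}\iota_i'.
\]
Each $U_i$ is spanned by vectors of $\Gamma_i$ of Euclidean length at most
$\sqrt g\,\sigma$. Taking covolumes inside the real spans, we get
$\covol\Gamma_0\le(\sqrt g\,\sigma)^{d_0}$ and
\[
 \covol\Gamma_i\le(\sqrt g\,\sigma)^{d_i-d_{i-1}}\covol(\Gamma_{i-1})/\iota_i'.
\]
By \eqref{eq:M}, the nonzero vectors of $\Gamma_n$ have length at least
$\sqrt g\,N\fq_n^{-1/g}$. Minkowski's theorem gives
$\covol\Gamma_n\ge N\fq_n^{-d_n/g}$. Therefore
\[
 \prod_i\iota(\fq_{i-1},\fp_i)\le(g\sigma x)^gN\fq_n^{1/8}.
\]
The lemma follows from the definition of an exceptional step.
\end{proof}

\begin{proposition}\label{prop:tail}
There is an absolute constant $C_2$ with the following property. For each
$a\ge1$ there is a $y_*(a)$ such that, if $y_*(a)\le y\le D^{\theta/g}$ and $f$
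is $\fq_0$-admissible, then
\[
 \frac1V\sum_{\beta\in\BB}w(\beta)f(\beta)\,e^{a(\Omega_y(\beta)-C_2B)}
 \le e^{C_ag\Theta(y)}\,\EE(f),\qquad
 B=\frac{\log N\fq_0+g\log(g\sigma)}{\log y}.
\]
\end{proposition}

\begin{proof}
If $N\fq_0>D^\theta$, then $\Omega_y(\beta)\le\ell/\log y\le B/\theta$ and there
is nothing to prove. Assume that $N\fq_0\le D^\theta$.

List the primes with $y<p(\fp)\le D^{\theta/g}$ in a fixed order with $p(\fp)$
nondecreasing. Given $\beta\in\BB$, start with $\fq=\fq_0$ and the first prime.
At the current prime $\fp$, proceed as follows.
\begin{enumerate}
\item If the step from $\fq$ to $\fq\fp$ is exceptional, replace $\fq$ by
$\fq\fp$ and stay at $\fp$.
\item If it is not exceptional and $v_\fp(\beta)>v_\fp(\fq)$, replace $\fq$ by
$\fq\fp$, \emph{record} $\fp$, and stay at $\fp$.
\item Otherwise move to the next prime.
\end{enumerate}
Stop when the list is exhausted or as soon as $N\fq>D^\theta$. Every listed
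prime has norm at most $D^\theta$, so $N\fq\le D^{2\theta}$ throughout. Let $S$
be the multiset of recorded primes and put $k(S)=\sum_{\fp\in S}\deg\fp$.

\smallskip
\noindent\emph{Step 1. $\Omega_y(\beta)\le C_2\bigl(B+g\Theta(y)+k(S)\bigr)$.}
Let $\fq(x)$ be the ideal reached after all the steps with $p(\fp)\le x$.
By Lemma~\ref{lem:chain},
\[
 \log N\fq(x)\le2\log N\fq_0
 +2\sum_{\fp\in S,\ p(\fp)\le x}\log N\fp+8g\log(g\sigma x).
\]
Let $n$ be the sum of $\deg\fp$ over all steps of types (1) and (2). The steps
with $\sqrt x<p(\fp)\le x$ contribute at most $2\log N\fq(x)/\log x$ to $n$.
We sum over $x=y^2,y^4,y^8,\dots$. Only $O(\Theta(y))$ of these values are
needed, and the sum of $1/\log x$ over those with $x\ge p$ is at most $2/\log p$.
Hence $n\le C(B+g\Theta(y)+k(S))$.

Whenever we move past a prime $\fp$, we have $v_\fp(\beta)\le v_\fp(\fq)$.
So these primes contribute at most $B+n$ to $\Omega_y(\beta)$. Recall that
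$N(\beta)\le D$. If the list is exhausted, the other primes contribute at most
$g/\theta$. If the process stops early at a prime above $p$, they contribute at
most
\[
 \frac{\ell}{\log p}\le\frac{\log N\fq}{\theta\log p}\le\frac{B+n}{\theta}.
\]

\smallskip
\noindent\emph{Step 2. The sum over $S$.}
The multiset $S$ determines the whole sequence of ideals $\fq$, since the steps
of type (1) do not depend on $\beta$. Every $\beta$ with record $S$ satisfies the
divisibility conditions of the steps of type (2). At each stage, the product of
$f$ and the indicators of the conditions met so far is $\fq$-admissible.
Repeated use of Lemma~\ref{lem:step} therefore gives
\[
 \frac1V\sum_{\beta\text{ with record }S}w(\beta)f(\beta)
 \le\EE(f)\prod_{\fp\in S}\pi_\fp .
\]
Here $\pi_\fp=N\fp^{-3/4}$ if $\deg\fp\ge2$. If $\deg\fp=1$, we may take
$\pi_\fp=N\fp^{-1}$, because $\iota(\fq,\fp)$ is then $1$ or $N\fp$.

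Choose $y_*(a)$ so that $e^{aC_2}y_*(a)^{-3/4}\le\frac12$. Then
\[
 \sum_Se^{aC_2k(S)}\prod_{\fp\in S}\pi_\fp
 \le\prod_\fp\bigl(1-e^{aC_2\deg\fp}\pi_\fp\bigr)^{-1}
 \le\exp\Bigl(C_a\,g\sum_{y<p\le D^{1/g}}\frac1p\Bigr)\le e^{C_ag\Theta(y)}.
\]
Together with Step~1, this proves the proposition.
\end{proof}

\section{Sieve weights and genus characters}\label{sec:sieve}

Put
\[
 Y=\max\bigl\{D^{1/(\log g)^2},\ \Delta^{1/2^{19}}\bigr\}.
\]
Let $1\le y'\le y\le x$ and put $Q=(y')^{4C_1g}$. Assume that $x^g\le Y$ and
$Q\le Y$. Write
\[
 P(y')=\prod_{p(\fp)\le y'}\Bigl(1-\frac1{N\fp}\Bigr).
\]

We first recall Selberg's weights \cite[Chapter~6]{IK}. Let $\mathcal E$ be the
set of squarefree $y'$-smooth ideals of norm at most $\sqrt Q$. There are real
numbers $\lambda_\fe$ for $\fe\in\mathcal E$, with $\lambda_{\OO_F}=1$ and
$|\lambda_\fe|\le1$, such that
\[
 \sum_{\fe,\fe'}\frac{\lambda_\fe\lambda_{\fe'}}{N(\fe\cap\fe')}
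 =\Bigl(\sum_{\fe\in\mathcal E}\prod_{\fp\mid\fe}\frac1{N\fp-1}\Bigr)^{-1}.
\]
The right side is at most $2P(y')$. Indeed, form a random squarefree ideal by
including each $\fp$ with $p(\fp)\le y'$ independently with probability
$1/N\fp$. By \eqref{eq:mertens} and Markov's inequality, it lies in $\mathcal E$
with probability at least $\frac12$.

Let $\fd$ be the product of the odd primes $\fp$ that ramify in $K$ and satisfy
$p(\fp)\le y$. For $\fp\mid\fd$, let $\chi_\fp$ be the character of
$F_\fp^\times$ whose kernel is the group of local norms. For an ideal $\fs$ and
$\beta\in\fs\fL$, put $\psi_{\fs,\fp}(\beta)=0$ if $\fs\fp\mid\beta$, and
$\psi_{\fs,\fp}(\beta)=\chi_\fp(\beta/\xi)$ otherwise. Up to sign, this is the
quadratic character of $\fs\fL/\fs\fp\fL\cong\OO_F/\fp$. Define
\begin{equation}\label{eq:fs}
 f_\fs(\beta)=\one_{\fs\mid\beta}\,
 \Bigl(\sum_{\fe\in\mathcal E,\ \fs\fe\mid\beta}\lambda_\fe\Bigr)^2
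 \prod_{\fp\mid\fd}\bigl(1+\psi_{\fs,\fp}(\beta)\bigr).
\end{equation}
This function is $\fs\fd$-admissible. Suppose that $\beta\in\BB$, that
$\fs\mid\beta$ and that $\fs_y=\beta_y$. Then $f_\fs(\beta)=\tau(\fd)$. At most
$g+\log\Delta/\log y$ ramified primes fail to divide $\fd$. So for such $\beta$
and for $y>1$ we have
\begin{equation}\label{eq:majorant}
 2^tr(\beta)\le2^{\,g+2^{19}\log Y/\log y}\;
 r(\fs_y)\,f_\fs(\beta)\,2^{\Omega_y(\beta)}.
\end{equation}

\begin{proposition}\label{prop:level}
Let $\varepsilon>0$ and $b\ge1$. Let $b_1$ and $g$ be large in terms of
$\varepsilon$ and $b$, and suppose that $Y\ge\ell^{b_1g}$. Let
$0\le\eta\le1/10$ satisfy $\eta\log x\le2b$. Let $c(\fs)$ be supported on the
$x$-smooth ideals of norm at most $Y^2$, with $0\le c(\fs)\le\tau(\fs)N\fs^\eta$.
Then
\[
 \sum_\fs c(\fs)\,\EE(f_\fs)
 \le2g^{\varepsilon g}P(y')\sum_\fs\frac{c(\fs)}{N\fs}+\ell^{-g}.
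\]
\end{proposition}

\begin{proof}
Expanding \eqref{eq:fs}, we get
\begin{equation}\label{eq:expand}
 f_\fs=\sum_{\fe,\ff}\lambda^*_\fe\,f_{\fs,\fe,\ff},\qquad
 f_{\fs,\fe,\ff}=\one_{\fs\fe\mid\beta}\prod_{\fp\mid\ff}\psi_{\fs,\fp}.
\end{equation}
Here $\fe$ is squarefree and $y'$-smooth, $N\fe\le Y$ and
$|\lambda^*_\fe|\le\tau(\fe)^2$. The ideal $\ff$ divides $\fd$, and we may assume
that it is prime to $\fe$. The terms with $\ff\ne\OO_F$ have mean zero, so
$\widehat f_\fs(0)\le2P(y')/N\fs$. Since $p^\eta\le e^{2b}$ for $p\le x$ and
$\eta\le1/10$, the Euler product gives
\begin{equation}\label{eq:rankin}
 \sum_{\fm\ x\text{-smooth}}\tau(\fm)^4N\fm^{\eta-1}\le\ell^{C_bg}.
\end{equation}

\smallskip
\noindent\emph{Case 1. $Y=D^{1/(\log g)^2}$.}
We use \eqref{eq:poisson}. Every $\alpha$ that contributes lies in
$\HH(Y^{3+2^{19}})$, which is within the range of
Proposition~\ref{prop:count}. Put $X_0=\ell^{b_0g}$, where $b_0\le b_1$ is large
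in terms of $b$.

We claim that $|\HH(X_0)|\le g^{\varepsilon g}$. For $\ell\le g^3$ this follows
from Proposition~\ref{prop:count} with $\delta=\varepsilon/(3b_0)$. For
$\ell>g^3$ we have $\HH(X_0)=\{0\}$. Indeed, for a nonzero $\alpha\in\HH(X_0)$,
Lemma~\ref{lem:rank} applied to $\Q+\Q\alpha$ would give
$2\le120(b_0+1)g^2(\log\ell)/\ell$. Since $f_\fs\ge0$, we have
$|\widehat f_\fs(\alpha)|\le\widehat f_\fs(0)$. So the elements of $\HH(X_0)$
give the first term of the bound.

Now let $\fh=\den\alpha$ have norm greater than $X_0$. By the evaluation of
quadratic Gauss sums, $\widehat f_{\fs,\fe,\ff}(\alpha)$ vanishes unless
$\ff\mid\fh$ and $\fh\mid\fs\fe\ff$. Its absolute value is at most
$N(\fs\fe)^{-1}N\ff^{-1/2}$. Put $\fm=\fs\fe$. By \eqref{eq:rankin} and
\eqref{eq:divisor},
\[
 \sum_\fs c(\fs)|\widehat f_\fs(\alpha)|
 \le\sum_{\ff\mid\fh}N\ff^{-1/2}
 \sum_{\substack{\fm\ x\text{-smooth}\\ \fh\mid\fm\ff}}\tau(\fm)^4N\fm^{\eta-1}
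 \le\ell^{C_bg}\,\frac{\tau(\fh)^5}{N\fh^{1/2}}\le\ell^{C_bg}N\fh^{-2/5}.
\]
Split the range of $N\fh$ dyadically and apply Proposition~\ref{prop:count} with
$\delta=1/10$. These $\alpha$ contribute at most $\ell^{C_bg}X_0^{-3/10}$.
This is at most $\ell^{-g}$ for a suitable $b_0$.

\smallskip
\noindent\emph{Case 2. $Y=\Delta^{1/2^{19}}$.}
We have $\kappa^g\le Y$. If $N\fq\le\Delta^{1/3}$, then \eqref{eq:M} shows that
$\fq^{-1}M$ has no nonzero element with $\|\alpha\|<\kappa$. By
\eqref{eq:poisson}, every coset of $\fq\fL$ in $\fL$ then has $w$-mass exactly
$V/N\fq$.

The prime factors of $\fd$ have norm at most $x^g\le Y$. We can therefore write
$\fd=\fd_1\cdots\fd_{10}$ with $N\fd_i\le\Delta^{1/8}$. Fix $\fs$. Let
$h_0\in\fs\fL$ and $h_i\in\fs\fd_i\fL$, for $1\le i\le10$, be independent random
elements with probabilities proportional to $w$. Put $h=h_1+\dots+h_{10}$ and
write $\mathbb E$ for expectation.

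The Fourier transform of $z^2w_0(z)$ also vanishes outside $(-1,1)$. By Poisson
summation, each coordinate of each $\kappa h_i$ has second moment
$\int z^2w_0(z)\,dz$. Also $w_0(z-z')\ge w_0(z)/(C(1+z'^2)^2)$. Jensen's inequality
now gives $\mathbb E\,w(\beta-h)\ge C^{-g}w(\beta)$. For $\beta\in\fs\fL$, the
probability that $h_0+h=\beta$ is $(N\fs/V)\,\mathbb E\,w(\beta-h)$. Since
$f_\fs\ge0$, it follows that
\begin{equation}\label{eq:shift}
 \EE(f_\fs)\le\frac{C^g}{N\fs}\,\mathbb E\,f_\fs(h_0+h).
\end{equation}

Insert \eqref{eq:expand}. If $N\ff\le\Delta^{1/5}$, then $h_0$ is uniform in
$\fs\fL/\fs\fe\ff\fL$. These terms contribute at most $2P(y')$ to
$\mathbb E\,f_\fs(h_0+h)$.

Suppose that $N\ff>\Delta^{1/5}$. Choose $i$ such that $\ff_i=\ff+\fd_i$ has norm
greater than $\Delta^{1/50}$. On $\fs\fL$, the function $f_{\fs,\fe,\ff}$ is a
product over $\fp\mid\fe\ff$ of functions on $\fs\fL/\fs\fp\fL$ bounded by one.
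The factors with $\fp\mid\fd_j$ do not depend on $h_j$. Let $\fm$ be the product
of the primes of $\fe\ff$ that divide no $\fd_j$ with $j\ne i$, and let $f'$ be
the product of the corresponding factors. The nine variables $h_j$ with
$j\ne0,i$ are uniform in $Z=\fs\fL/\fs\fm\fL$. One application of the
Cauchy--Schwarz inequality in each of them removes all the factors outside $f'$
and gives
\[
 \bigl|\mathbb E\,f_{\fs,\fe,\ff}(h_0+h)\bigr|^{512}
 \le\frac1{|Z|^{10}}\sum_{z_0,\dots,z_9\in Z}\ \prod_{\omega\in\{0,1\}^9}
 f'(z_0+\omega_1z_1+\dots+\omega_9z_9).
\]
The right side is a Gowers average. It factors over the primes of $\fm$, and
each factor has absolute value at most one. Let $\fp\mid\ff_i$. The $512$ shifts
of $z_0$ are distinct modulo $\fp$, except for a proportion $O(1/N\fp)$ of the
tuples $(z_1,\dots,z_9)$. When they are distinct, Weil's bound for the quadratic
character \cite[Chapter~11]{IK} shows that the average over $z_0$ is
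$O(N\fp^{-1/2})$. By \eqref{eq:divisor}, the right side is at most
$C^gN\ff_i^{-1/4}$. Hence
\[
 \bigl|\mathbb E\,f_{\fs,\fe,\ff}(h_0+h)\bigr|\le C^g\Delta^{-1/2^{17}}=C^gY^{-4}.
\]
By \eqref{eq:divisor} there are at most $C^gY$ ideals $\ff$, and
$\sum|\lambda^*_\fe|\le Y^2\zeta_F(2)^4\le C^gY^2$. Thus \eqref{eq:shift} gives
\[
 \EE(f_\fs)\le\frac{C^g}{N\fs}\Bigl(P(y')+\frac1Y\Bigr).
\]
We sum over $\fs$ and use \eqref{eq:rankin} and $Y\ge\ell^{b_1g}$.
\end{proof}

\section{The divisor sum}\label{sec:sum}

We no longer assume \eqref{eq:largeD}.

\begin{proposition}\label{prop:main}
For all sufficiently large $g$,
\[
 2^t\sum_{\beta\in\BB}r(\beta)\le g^{-\theta g/3}\,m\sqrt{D/D_F}\;\Pi .
\]
\end{proposition}

\begin{proof}
We choose absolute constants $\varepsilon$, $b$, $y_*$ and $b_1$ in this order.
The conditions on them appear in Steps~3--5.

\smallskip
\noindent\emph{Step 1. The case $\ell<3g\log g$.}
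By \eqref{eq:norm}, every nonzero $\beta\in\fL$ satisfies
$\sum|\beta_j|\ge g(m\sqrt D)^{-1/g}$. If $\BB$ is not empty, the packing bound
gives $|\BB|\le(3R/g)^gm\sqrt D$. By \eqref{eq:divisor},
$2^tr(\beta)\le C^gD^{1/50}$. Also $\sqrt{D_F}\le D^{1/4}$ and $D<g^{3g}$. Hence
\[
 2^t\sum_{\beta\in\BB}r(\beta)\le C^gg^{-9g/100}\,m\sqrt{D/D_F}.
\]
This suffices, since $\Pi\ge(C\log g)^{-g}$ by \eqref{eq:Pi}.

From now on assume \eqref{eq:largeD}. Since $w\ge C^{-g}$ on $\BB$, it is enough
to prove that
\begin{equation}\label{eq:goal}
 T:=\frac{2^t}V\sum_{\beta\in\BB}w(\beta)r(\beta)\le\kappa^{g/2}\,\Pi .
\end{equation}

\smallskip
\noindent\emph{Step 2. The case $Y<\ell^{b_1g}$.}
Here $\ell\le g(\log g)^4$ and $\log\Delta=O(g\log g)$. Put $y=\sqrt{\log g}$.
There are at most $gy$ primes with $p(\fp)\le y$. Therefore
\[
 t\le gy+\frac{\log\Delta}{\log y}=o(g\log g),\qquad
 r(\beta_y)\le\Bigl(1+\frac{2\ell}{gy}\Bigr)^{gy}=g^{o(g)}.
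\]
Apply Proposition~\ref{prop:tail} with $f=1$, $\fq_0=\OO_F$ and $Q=a=1$. Both $B$
and $g\Theta(y)$ are $o(g\log g)$, so $T\le g^{o(g)}\EE(1)$.

By \eqref{eq:poisson}, $\EE(1)\le|\HH(1)|$. By Lemma~\ref{lem:rank} and
\eqref{eq:largeD}, the set $\HH(1)$ spans a space of dimension at most
$40\theta g$. Its elements are algebraic integers, so the packing bound gives
$|\HH(1)|\le(1+2\kappa)^{40\theta g}\le\kappa^{g/10}$. Finally $\Pi\ge g^{-o(g)}$ by
\eqref{eq:Pi}. This proves \eqref{eq:goal}.

\smallskip
\noindent\emph{Step 3. The main range.}
Assume now that $Y\ge\ell^{b_1g}$. Put
\[
 u_j=2^j\varepsilon g\log g,\qquad y_j=Y^{1/u_j}\qquad(j\ge0).
\]
For large $g$ we have $y_0^{4C_1g}\le Y$, $y_0^g\le Y$ and
$(\kappa y_0)^g\le D^\theta$. Also $\Theta(y_j)\le1+j+3\log\log g$. Let $y_*$
exceed $e^{10b}$ and the thresholds $y_*(1)$ and $y_*(b+1)$ of
Proposition~\ref{prop:tail}. We take $\varepsilon\le1$ and $b_1\ge\log y_*$, so
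that $y_0\ge y_*$. Let $J$ be the largest index with $y_J\ge y_*$.
Put $C_3=2^{20}C_2$. We divide $\BB$ into the following sets:
\begin{align*}
 \BB'&:\quad N\beta_{y_0}\le Y,\quad \Omega_{y_0}(\beta)\le(C_3+1)u_0;\\
 \BB_0&:\quad N\beta_{y_0}\le Y,\quad \Omega_{y_0}(\beta)>(C_3+1)u_0;\\
 \BB_j&:\quad N\beta_{y_j}\le Y<N\beta_{y_{j-1}}\qquad(1\le j\le J);\\
 \BB''&:\quad Y<N\beta_{y_J}.
\end{align*}
Let $T'$, $T_j$ and $T''$ be their contributions to $T$. We shall use the identity
\begin{equation}\label{eq:euler}
 P(y)\sum_{\fs\ y\text{-smooth}}\frac{r(\fs)}{N\fs}=\Pi(y).
\end{equation}

For $\beta\in\BB'$ take $\fs=\beta_{y_0}$ and $y'=y=x=y_0$. Apply
\eqref{eq:majorant}, and then Proposition~\ref{prop:level} with $c(\fs)=r(\fs)$.
By \eqref{eq:euler} and \eqref{eq:Pi},
\[
 T'\le e^{Cu_0}\bigl(2g^{\varepsilon g}\Pi(y_0)+\ell^{-g}\bigr)
 \le g^{C\varepsilon g}\,\Pi
\]
for large $g$. We fix $\varepsilon$ so small that $T'\le\kappa^{g/4}\Pi$.

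\smallskip
\noindent\emph{Step 4. The sets $\BB_j$.}
Let $0\le j\le J$. Take
\[
 y=Q=y_j,\qquad y'=y^{1/(4C_1g)},\qquad x=\min\{y^2,y_0\},\qquad \eta=b/\log y.
\]
For $\beta\in\BB_0$ put $\fs=\beta_y$ and $a=b+1$. For $\beta\in\BB_j$ with
$j\ge1$ put $a=1$, and choose $\fs$ with
\[
 \beta_y\mid\fs\mid\beta_x,\qquad Y<N\fs\le Y^2.
\]
This is possible because the primes involved have norm at most $Y$. In both cases
\begin{equation}\label{eq:gain}
 2^{\Omega_y(\beta)}\le e^{(C_3-b)u_j}\,N\fs^\eta\,e^{a(\Omega_y(\beta)-C_3u_j)}.
\end{equation}
For $j=0$ this holds because $\Omega_y(\beta)-C_3u_0>u_0$. For $j\ge1$ it holds
because $N\fs^\eta>e^{bu_j}$.

Combine \eqref{eq:majorant} and \eqref{eq:gain}. For each $\fs$, apply
Proposition~\ref{prop:tail} with $f=f_\fs$ and $\fq_0=\fs\fd$. Here
$N\fq_0\le Y^{2+2^{19}}$, so $B\le2^{20}u_j$ and $C_2B\le C_3u_j$. We obtain
\[
 T_j\le e^{(C-b)u_j+C_bg\Theta(y)}\sum_\fs r(\fs_y)N\fs^\eta\,\EE(f_\fs),
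\]
where $\fs$ runs over the $x$-smooth ideals of norm at most $Y^2$. The constant
$C$ does not depend on $b$.

Now use Proposition~\ref{prop:level}. For primes of degree one with $p\le x$ we
have $p^{\eta}-1\le C_b\log p/\log y$. The primes of higher degree contribute a
factor at most $C^g$ to the Euler product. So \eqref{eq:mertens} and
\eqref{eq:euler} give
\[
 P(y')\sum_\fs r(\fs_y)N\fs^{\eta-1}\le C_b^{\,g}\,\frac{P(y')}{P(y)}\,\Pi(y)
 \le(C_b\,g)^g\,\Pi(y).
\]
By \eqref{eq:Pi},
\[
 T_j\le\exp\bigl((C-b)2^j\varepsilon g\log g+2g\log g+C_bg(j+\log\log g)\bigr)\,\Pi .
\]
We fix $b$ with $(b-C)\varepsilon\ge4$. Then $T_j\le2^{-j}\Pi$ for all $j$ when
$g$ is large.

\smallskip
\noindent\emph{Step 5. The set $\BB''$.}
Here $y_J<y_*^2$ is bounded in terms of $b$. Choose $\fs\mid\beta_{y_J}$ with
$Y<N\fs\le Y^2$. Then \eqref{eq:gain} holds with $j=J$, $y=y_J$ and $a=1$. In place
of \eqref{eq:majorant} we use
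\[
 t\le gy_J+2^{19}u_J,\qquad r(\beta_{y_J})\le(2\ell)^{gy_J}.
\]
Apply Proposition~\ref{prop:tail} with $f=\one_{\fs\mid\beta}$, $\fq_0=\fs$ and
$Q=1$. This $f$ is the function \eqref{eq:fs} for the parameters $y'=y=1$, so
Proposition~\ref{prop:level} applies with $x=y_J$ and $c(\fs)=N\fs^\eta$. With
\eqref{eq:rankin} and the same constant $C$ as in Step~4, we get
\[
 T''\le\ell^{C_bg}e^{(C-b)u_J}\le\ell^{C_bg}e^{-u_J},\qquad
 u_J\ge\frac{b_1g\log\ell}{2\log y_*}.
\]
We fix $b_1$ so large that $T''\le\ell^{-g}\le\Pi$.

Altogether $T\le(\kappa^{g/4}+3)\Pi$, which proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C} and Corollary~\ref{cor:B}]
By Lemmas~\ref{lem:unfold} and~\ref{lem:L} and Proposition~\ref{prop:main}, the
proportion of short classes in $G$ is at most
\begin{equation}\label{eq:final}
 C^g\,g^{-\theta g/3}\,m\,\delta_K^{-1}.
\end{equation}
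Since $\theta/3>10^{-5}$, the case $m=1$ gives Theorem~\ref{thm:C}.

Let $K$ be a Weyl field. Suppose that a Jacobian $A$ has an isogeny of degree at
most $g^{g/10^5}$ onto an abelian variety with CM by $\OO_K$. Give $A$ its
canonical polarization. The lattice of the target contains
$\fa=\OO_K\Lambda$, so $m\le g^{g/10^5}$. By Lemma~\ref{lem:HJ}, the bound
\eqref{eq:final} is less than $\frac14$ for large $g$. On the other hand, every
$A^\sigma$ is the Jacobian of a conjugate curve. By \eqref{eq:BS} it satisfies
$\mu(A^\sigma)\le R$. This contradicts Lemma~\ref{lem:galois} and proves
Theorem~\ref{thm:A}.

Finally, for each $g$ with $4\le g<g_0$ there are only finitely many curves of
genus $g$ whose Jacobian has CM by a Weyl field \cite{ChaiOort,TsimermanAO}.
This gives Corollary~\ref{cor:B}.
\end{proof}

\end{document}
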